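\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\begin{center} \large \bf A smooth quartic three-fold is not \\
a finite quotient of a rational variety
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{0.3cm}

\begin{quote}\small
We find all uniruled Galois covers, with arbitrary ramification, of
all smooth complex quartics in $\PP^4$. A non-trivial one exists
exactly when the quartic contains a line through two Eckardt points.
It then has degree 3 and is birational to a birationally rigid Fano
hypersurface in $\PP(1,1,3,4,4)$. Hence the function field of a smooth
quartic, even a unirational one, is never the field of invariants of a
finite group of Cremona transformations. The proof rests on a sharp
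bound for the singularities of prime divisors on the quartic.

Bibliography: 18 items.
\end{quote}

\section*{Introduction}

{\bf 0.1. The main result.} Throughout the paper $V\subset\PP^4$ is an
arbitrary smooth complex hypersurface of degree 4, and $H=-K_V$ is the
hyperplane class, which generates $\mathop{\rm Pic}V$. A {\it cover}
of $V$ is a dominant rational map $Y\dashrightarrow V$ from a smooth
projective three-fold, considered up to birational equivalence over
$V$. In other words, it is a finite extension $\CC(V)\subset\CC(Y)$.
The cover is {\it Galois} if this extension is.

A point $o\in V$ is an {\it Eckardt point} if the section of $V$ by
the tangent hyperplane at $o$ is a cone with vertex $o$. Suppose that
$V$ contains a line through two distinct Eckardt points, and let
$h_1,h_2$ be equations of the tangent hyperplanes at these points. We
call the cover with the function field
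$$
\CC(V)\left(\sqrt[3]{h_1/h_2}\right)
$$
{\it exceptional}. A general quartic has no exceptional covers. The
quartic
$$
x_0^3x_2+x_1^3x_3+x_2^4+x_3^4+x_4^4=0
$$
has one, with $h_1=x_2$ and $h_2=x_3$.

{\bf Theorem 0.1.} {\it Let $Y\dashrightarrow V$ be a Galois cover of
degree at least 2.

{\rm (i)} If it is not exceptional, then $Y$ carries a non-zero
regular pluricanonical form. In particular, $Y$ is not uniruled.

{\rm (ii)} If it is exceptional, then $Y$ is birational to a
quasi-smooth hypersurface of degree 12 in $\PP(1,1,3,4,4)$, which is a
birationally rigid Fano variety.}

Iskovskikh and Manin \cite{IM} proved that $V$ is not rational.
Theorem 0.1 extends this to all Galois covers of $V$.

{\bf Theorem 0.2.} {\it Let $G$ be a finite group of birational
self-maps of a three-fold $Y$, and assume that $\CC(Y)^G\cong\CC(V)$.
Then $Y$ is not birational to a Mori fibre space over a base of
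positive dimension. In particular,
$$
\CC(V)\not\cong\CC(z_1,z_2,z_3)^G
$$
for every finite subgroup $G\subset\mathop{\rm Bir}\PP^3$.}

Some smooth quartics are unirational \cite{Segre}. For them
Theorem 0.2 says that no dominant map $\PP^3\dashrightarrow V$ is
Galois. Note also that if $V$ has no exceptional covers, then a
non-trivial tower of radical extensions of $\CC(V)$ never gives the
function field of a uniruled variety. Indeed, the first non-trivial
step of the tower is Galois, and regular pluricanonical forms pull
back to the later steps.\vspace{0.3cm}

{\bf 0.2. Singularities of prime divisors.} A birational map is
controlled by a mobile linear system, whereas a Galois cover is
controlled by its branch divisor, which does not move. We therefore
need to exclude maximal singularities of a single divisor. As usual, a
pair is {\it canonical} if all exceptional divisors have non-negative
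discrepancy.

{\bf Theorem 0.3.} {\it For every prime divisor $D\sim eH$ on $V$ with
$e\geqslant2$, the pair $(V,\frac1eD)$ is canonical.}

The condition $e\geqslant2$ is necessary, since a hyperplane section
of a smooth quartic may have a point of multiplicity 3 or 4.

If Theorem 0.3 fails for $D$, then the Noether--Fano inequality
\begin{equation}\label{NF}
\ord_ED>e\cdot a(E,V)
\end{equation}
holds for an exceptional divisor $E$ over $V$. We will see that $E$
can be taken to come from a weighted blow up of a point, with weights
$(1,a,b)$ and $a\leqslant b$. The usual self-intersection cycle is not
available for a single divisor. Instead we cut $D$ by a K3 surface
adapted to the weighted blow up, and show that the resulting curve is
too singular for its arithmetic genus.\vspace{0.3cm}

{\bf 0.3. The structure of the paper.} In \S 1 Theorems 0.1 and 0.2
are deduced from Theorem 0.3. Most of that section deals with covers
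branched only along hyperplane sections, among which the exceptional
covers appear. In \S 2 we pass from the inequality (\ref{NF}) to
curves on quartic surfaces. In \S 3 we estimate the genus of these
curves and finish the proof of Theorem 0.3.\vspace{0.3cm}

{\bf 0.4. Earlier work.} The L\"uroth problem has three classical
counterexamples: the cubic three-fold \cite{CG}, the Artin--Mumford
double solid \cite{AM}, and the unirational smooth quartics
\cite{IM,Segre}. The first two have rational double covers, so they
are quotients of rational varieties by involutions. By Theorem 0.2 the
third is not such a quotient for any finite group.

The theory that grew out of \cite{IM} mostly concerns maps of degree
one. For its extension to singular quartics see \cite{Pukh24}, the
starting point of this work. Maps of higher degree were taken up by
Pukhlikov in \cite{Pukh20}. He showed that a general hypersurface of
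degree $M+1$ in $\PP^{M+1}$, $M\geqslant5$, has no non-trivial
rationally connected Galois cover with abelian group. The idea of
applying canonicity of divisors to the branch locus comes from that
paper, and the canonicity used there comes from \cite{Pukh05}.
Theorem 0.1 concerns dimension 3, all finite groups and all smooth
members of the family. Its part (ii) shows that the absence of
rationally connected abelian covers can fail for special smooth
members.

Lower bounds for log canonical thresholds of divisors on a general
quartic three-fold were obtained in \cite{CPW}. The genus of an
irreducible curve was used to bound such thresholds on quartic
surfaces in \cite{ACS}. We also rely on Kawakita's classification of
contractions to a smooth point \cite{Kaw}, on a theorem of de Fernex,
Ein and Musta\c{t}\u{a} \cite{dFEM}, and on the rigidity theorem of
Cheltsov and Park \cite{CP}.

We do not decide whether a general quartic is unirational; see
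\cite{Mas} for recent singular unirational examples. For covers that
are not Galois our method gives only the restriction on ramification
in Proposition 1.1.


\section{Covers and pluricanonical forms}

In this section we assume Theorem 0.3 and construct regular
pluricanonical forms on covers of $V$. We use freely that $V$ contains
no plane, and that a hyperplane section of a smooth hypersurface of
degree at least 2 has only isolated singularities, because the Gauss
map is finite.\vspace{0.3cm}

{\bf 1.1. Pulling back forms.} Let $\pi\colon Y\dashrightarrow V$ be a
cover and $\Gamma\sim_{\mathbb Q}H$ a ${\mathbb Q}$-divisor on $V$. If
$N\Gamma$ is integral, there is a rational $N$-canonical form $\theta$
on $V$ with divisor $-N\Gamma$. For a prime divisor $F\subset Y$, the
valuation $\ord_F$ restricts on $\CC(V)$ to $m_F\ord_E$, where $E$ is
a prime divisor over $V$ and $m_F$ is the ramification index. The
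Hurwitz formula gives
\begin{equation}\label{hurwitz}
1+\frac1N\ord_F\pi^*\theta=m_F\bigl(1+a(E,V,\Gamma)\bigr);
\end{equation}
see the proof of \cite[Proposition 5.20]{KM}.

We will also need the following result, which is
\cite[Theorem 0.2]{dFEM} for a single equation.

{\bf Theorem 1.1.} {\it Let $\Psi$ be a form of degree $d$ on $\CC^n$
and $c$ its log canonical threshold. Let $Z$ be the locus where the
pair $(\CC^n,c\cdot\{\Psi=0\})$ is not klt, and $r$ the codimension of
$Z$. Then $c\geqslant r/d$. If equality holds, then $Z$ is a linear
subspace and $\Psi$ is invariant under translations by $Z$.}

In particular, a reduced plane quartic curve has log canonical
threshold at least $\frac12$.\vspace{0.3cm}

{\bf 1.2. Completely ramified divisors.} We first complement
Theorem 0.3 by a statement about hyperplane sections.

{\bf Lemma 1.1.} {\it Let $T_1,T_2,T_3$ be distinct hyperplane
sections of $V$ and $\Gamma=\frac13(T_1+T_2+T_3)$. Then $(V,\Gamma)$
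is canonical.}

{\bf Proof.} The multiplicity of $\Gamma$ along any curve is at most
1, so a divisor of negative discrepancy must be centred at a point
$o$. Let $S$ be a general hyperplane section through $o$. Then
$(V,S+\Gamma)$ is not log canonical at $o$. By inversion of adjunction
\cite[Theorem 5.50]{KM}, neither is $(S,\Gamma|_S)$.

The curves $C_i=T_i\cap S$ are reduced plane quartics with no common
components. At most one $T_i$ is singular at $o$, so we may assume
that each of $C_2,C_3$ is smooth at $o$ or misses $o$. Since
$(C_1\cdot C_i)=4$, inversion of adjunction shows that
$(S,C_i+\frac14C_1)$ is log canonical at $o$ for $i=2,3$.

The pair $(S,\frac12C_1)$ is also log canonical at $o$. Indeed, if
$C_1$ is singular there, its plane is tangent to $S$, and a projection
identifies the germ of $(S,C_1)$ with that of the plane curve. Now
$$
\Gamma|_S=\tfrac13\left(C_2+\tfrac14C_1\right)
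+\tfrac13\left(C_3+\tfrac14C_1\right)+\tfrac13\left(\tfrac12C_1\right)
$$
is a convex combination of log canonical boundaries, a contradiction.
Q.E.D.

Call a prime divisor $D\subset V$ {\it completely ramified} in a cover
$Y\dashrightarrow V$ if every extension of $\ord_D$ to $\CC(Y)$ has
ramification index at least 2. In a Galois cover, every component of
the branch divisor has this property.

{\bf Proposition 1.1.} {\it Let $Y\dashrightarrow V$ be a cover, not
necessarily Galois, and assume that $Y$ has no non-zero regular
pluricanonical forms. Then at most two prime divisors on $V$ are
completely ramified, and they are hyperplane sections.}

{\bf Proof.} If a prime divisor $D\sim eH$ with $e\geqslant2$ is
completely ramified, take $\Gamma=\frac1eD$. If three hyperplane
sections are completely ramified, take $\Gamma$ as in Lemma 1.1. In
both cases $(V,\Gamma)$ is canonical and the coefficients of $\Gamma$
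are at most $\frac12$. In (\ref{hurwitz}) we then have either
$a(E,V,\Gamma)\geqslant0$, or $a(E,V,\Gamma)\geqslant-\frac12$ and
$m_F\geqslant2$. So $\pi^*\theta$ is regular, contrary to the
assumption. Q.E.D.\vspace{0.3cm}

{\bf 1.3. The complement of two hyperplane sections.} For the rest of
this section $P_i=\{h_i=0\}$, $i=1,2$, are distinct hyperplanes and
$T_i=V\cap P_i$. The surfaces $T_1$ and $T_2$ may be tangent along a
curve, so the next lemma needs an argument.

{\bf Lemma 1.2.} {\it The function $h_1/h_2$ induces an isomorphism}
$$
\pi_1\bigl(V\setminus(T_1\cup T_2)\bigr)\cong\pi_1(\CC^*).
$$

{\bf Proof.} We use the Lefschetz theorem in the following form: a
smooth connected locally closed three-fold in a projective space has
the same fundamental group as its general hyperplane section
\cite[Part II, \S\S 1.2, 5.1]{GM}.

Replace $V$ by a general hyperplane section $S\subset\PP^3$, and take
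coordinates $(u_0:u_1:h_1:h_2)$ on $\PP^3$. The surface $S$ and the
two curves $S\cap\{h_i=0\}$ are smooth. The equation of $S$ restricts
to a non-zero form $\varphi(u_0,u_1)$ on the line $\{h_1=h_2=0\}$.

Consider all quartic forms on $\PP^3$ with this restriction. Those for
which the surface and the two curves are smooth form a connected open
subset of an affine space. For each of them the curves meet at the
roots of $\varphi$, and their local intersection numbers are the
multiplicities of the roots. Blowing up these points, and the
infinitely near intersection points, in the whole family gives a
smooth proper family with a relative normal crossing divisor. The
complements of the two curves therefore form a locally trivial
fibration, and it suffices to treat a general form in the family.

For a general form, the complement is a general hyperplane section of
$$
\PP^3\setminus\{h_1h_2=0\}\cong\CC^2\times\CC^*
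$$
in the embedding given by $\varphi$ and the quartic forms in the ideal
$(h_1,h_2)$. A second application of the Lefschetz theorem finishes
the proof. Q.E.D.\vspace{0.3cm}

{\bf 1.4. Cyclic covers.} We now study the singularities of boundaries
supported on $T_1\cup T_2$.

{\bf Lemma 1.3.} {\it Let $c_1,c_2$ be positive rational numbers with
$c_1+c_2=1$. Assume that $(V,c_1T_1+c_2T_2)$ is not klt at a point
$o$. Then, after possibly exchanging the indices,
$c_1\geqslant\frac23$, and if $c_1=\frac23$, then $T_1$ is a cone with
vertex $o$ and $o\in T_2$.}

{\bf Proof.} The pair is klt wherever neither $T_i$ is singular. So we
may assume that $T_1$ is singular at $o$, that is, $P_1$ is tangent to
$V$ at $o$. Project $V$ to $P_1$ from a point of $P_2\setminus P_1$.
This is a local analytic isomorphism at $o$, and it identifies our
pair with the germ of
$$
(P_1,\ c_1T_1+c_2\Pi),\qquad \Pi=P_1\cap P_2.
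$$
The latter pair is klt outside the finite set
$\mathop{\rm Sing}T_1$.

Write $c_1=j/m$, and let $g$ and $\lambda$ be equations of $T_1$ and
$\Pi$ in $P_1$. Apply Theorem 1.1 to the form
$\Psi=g^j\lambda^{m-j}$ of degree $m+3j$ on $\CC^4$. We have
$c\leqslant\frac1m$, so $Z$ lies in a finite union of lines and
$r\geqslant3$. Hence
$$
\frac1m\geqslant c\geqslant\frac{r}{m+3j}\geqslant\frac3{m+3j},
$$
which gives $c_1\geqslant\frac23$. If $c_1=\frac23$, all these
inequalities are equalities. Then $Z$ is the line representing $o$,
and both $g$ and $\lambda$ are invariant under translations along it.
Q.E.D.

{\bf Proposition 1.2.} {\it Let $\CC(Y)=\CC(V)(\sqrt[m]{h_1/h_2})$
with $m\geqslant2$. If this cover is not exceptional, then $Y$ has a
non-zero regular 3-form.}

{\bf Proof.} Let $\omega$ be a rational 3-form on $V$ with divisor
$-T_2$. For $0<j<m$ consider the rational 3-form
$$
\omega_j=(h_1/h_2)^{-j/m}\,\pi^*\omega
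$$
on $Y$. Its $m$-th power is the pull back of a form with divisor
$-m\Gamma_j$, where $\Gamma_j=\frac jmT_1+\frac{m-j}mT_2$. If
$(V,\Gamma_j)$ is klt, then (\ref{hurwitz}) gives $\ord_F\omega_j>-1$
for all $F$. These orders are integers, so $\omega_j$ is regular.

If $m\neq3$, take $j=\lfloor m/2\rfloor$. Both coefficients of
$\Gamma_j$ are smaller than $\frac23$, so the pair is klt by
Lemma 1.3.

Let $m=3$, and suppose that neither $\Gamma_1$ nor $\Gamma_2$ gives a
klt pair. By Lemma 1.3, $T_1$ is a cone with vertex $o_1\in T_2$ and
$T_2$ is a cone with vertex $o_2\in T_1$. The points are distinct
because their tangent hyperplanes are, and the line joining them lies
on $T_1$. So the cover is exceptional. Q.E.D.\vspace{0.3cm}

{\bf 1.5. The exceptional covers.} Let $o_1,o_2$ be distinct Eckardt
points on a line contained in $V$, and $P_1,P_2$ their tangent
hyperplanes. Both hyperplanes contain this line. They are distinct,
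since otherwise $T_1$ would be singular along the line. Choose
coordinates with
$$
o_1=(1:0:0:0:0),\quad o_2=(0:1:0:0:0),\quad h_1=x_2,\quad h_2=x_3.
$$
In the equation $f$ of $V$, every monomial containing $x_0$ is
divisible by $x_2$, and every monomial containing $x_1$ is divisible
by $x_3$. Therefore
$$
\Phi(s,t,z,y_0,y_1)=f\left(\frac{y_0}s,\frac{y_1}t,s^3,t^3,z\right)
$$
is a polynomial. It has degree 12 for the weights $(1,1,3,4,4)$. On
the open set $st\neq0$, the hypersurface
$\{\Phi=0\}\subset\PP(1,1,3,4,4)$ is the cover of $V$ obtained by
adjoining the cube root $s/t$ of $x_2/x_3$.

{\bf Lemma 1.4.} {\it This hypersurface is quasi-smooth.}

{\bf Proof.} We check that $d\Phi$ vanishes only at the origin. Let
$\alpha_0,\alpha_1,\gamma$ be the coefficients of $x_0^3x_2$,
$x_1^3x_3$, $x_4^4$ in $f$. The first two are non-zero because $V$ is
smooth at $o_1$ and $o_2$. The third is non-zero because $V$ does not
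contain the plane $\{x_2=x_3=0\}$.

Where $st\neq0$ the substitution is \'etale, so $d\Phi\neq0$. Where
$s=0$ and $t\neq0$, we use
$$
\Phi|_{s=0}=\alpha_0y_0^3+f\left(0,\frac{y_1}t,0,t^3,z\right).
$$
The form $f(0,x_1,0,x_3,x_4)$ defines a smooth plane curve, the base
of the cone $T_1$. The substitution in the three remaining variables
is \'etale, so again $d\Phi\neq0$. The case $t=0$, $s\neq0$ is
symmetric. Finally,
$$
\Phi|_{s=t=0}=\alpha_0y_0^3+\alpha_1y_1^3+\gamma z^4
$$
has no critical point other than the origin. Q.E.D.\vspace{0.3cm}

{\bf 1.6. Proof of Theorems 0.1 and 0.2.} Let $Y\dashrightarrow V$ be
a Galois cover of degree $m\geqslant2$ such that $Y$ has no non-zero
regular pluricanonical forms. By Proposition 1.1 its branch divisor is
contained in a union $T_1\cup T_2$ of two hyperplane sections. By
purity of the branch locus, the normalization of $V$ in $\CC(Y)$ is
\'etale over the complement. By Lemma 1.2,
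$\CC(Y)=\CC(V)(\sqrt[m]{h_1/h_2})$, and by Proposition 1.2 the cover
is exceptional. This proves Theorem 0.1 (i).

Hypersurfaces of degree 12 in $\PP(1,1,3,4,4)$ form family No.~17
among the 95 families of Fano three-fold hypersurfaces of index 1. By
the main theorem of \cite{CP}, every quasi-smooth member of these
families is birationally rigid. Together with Lemma 1.4, this proves
part (ii).

In Theorem 0.2, if $G$ is trivial, the claim is the birational
superrigidity of $V$; see \cite{IM} and \cite[Chapter 2]{Pukh13}.
Otherwise Theorem 0.1 shows that $Y$ is either not uniruled or
birational to a birationally rigid Fano variety. Neither possibility
allows a Mori fibre structure over a base of positive dimension.
Q.E.D.


\section{The method of maximal singularities}

We begin the proof of Theorem 0.3. Fix a prime divisor $D\sim eH$ with
$e\geqslant2$, and assume that (\ref{NF}) holds for some exceptional
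divisor $E$. In this section we put $E$ into a standard form and
describe the curves that will be used to exclude it.\vspace{0.3cm}

{\bf 2.1. Reduction to a weighted blow up.} On a smooth hypersurface,
a divisor cut out by a form of degree $e$ has multiplicity at most $e$
along every curve \cite[Chapter 2]{Pukh13}. So the centre of $E$ is
not a curve. It is a point $o\in V$.

Let $\psi$ be a local equation of $D$ at $o$. Take $N\geqslant\ord_ED$
and a linear system $\Sigma$ of large degree whose only base point is
$o$, with base ideal $(\psi)+{\mathfrak m}_o^N$. Then $\Sigma$ is
mobile and $\ord_E\Sigma=\ord_ED$, so $(V,\frac1e\Sigma)$ is not
canonical. By \cite[Proposition 2.10]{Co95}, there is an extremal
divisorial contraction onto $V$ from a terminal three-fold whose
exceptional divisor $E'$ satisfies
$$
\ord_{E'}D\geqslant\ord_{E'}\Sigma>e\cdot a(E',V).
$$
Its centre is the base point $o$.

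By Kawakita's theorem \cite{Kaw}, such a contraction is the weighted
blow up with weights $(1,a,b)$ in suitable local coordinates $(t,y,x)$
at $o$, where $a\leqslant b$ are coprime. Its discrepancy is $a+b$.
Thus every monomial $t^iy^jx^l$ of $\psi$ satisfies
\begin{equation}\label{monomials}
i+aj+bl>e(a+b).
\end{equation}

Let $T$ be the section of $V$ by the tangent hyperplane at $o$. It is
a prime divisor, and $T\neq D$ because $e\geqslant2$.\vspace{0.3cm}

{\bf 2.2. Weights and the genus.} Let $S\ni o$ be a smooth hyperplane
section on which $(t,x)$ are local coordinates. It is a K3 surface.
Fix a rational number $\beta\geqslant1$ and set
$$
\wt t=1,\qquad \wt x=\beta.
$$
The weight of a power series is the least weight of its monomials. The
weight of an effective divisor on $S$ is that of its equation at $o$;
it is additive.

{\bf Lemma 2.1.} {\it Let $R\subset S$ be an irreducible reduced curve
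and $w=\wt R$. Then
\begin{equation}\label{genus}
\sum_{j\geqslant1}\max\{0,\lfloor w-j\beta\rfloor\}\leqslant p_a(R).
\end{equation}
If equality holds, then $R$ is the only member of $|R|$ of weight
greater than $w-1-\beta$.}

{\bf Proof.} Let $\rho\colon\widetilde S\to S$ be a log resolution of
$R$ that extracts the divisor defined by our weights, and let
$\widetilde R$ be the strict transform of $R$. The adjoint ideal
$$
{\mathfrak a}=\rho_*{\cal O}_{\widetilde S}
(K_{\widetilde S/S}-\rho^*R+\widetilde R)
$$
fits into the exact sequence
$$
0\to{\cal O}_S\to{\mathfrak a}\otimes{\cal O}_S(R)\to
\rho_*\omega_{\widetilde R}\to0;
$$
see \cite[Proposition 9.3.48]{Laz}. Its colength is therefore
$p_a(R)-g(\widetilde R)$.

The vanishing condition along the extracted divisor shows that
${\mathfrak a}$ is contained in the ideal $I$ of functions of weight
greater than $w-1-\beta$ at $o$. The colength of $I$ is the number of
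pairs of positive integers $(i,j)$ with $i+j\beta\leqslant w$. This is
the left hand side of (\ref{genus}), which proves the inequality.

If equality holds, then ${\mathfrak a}=I$ and $g(\widetilde R)=0$. The
exact sequence then gives $h^0(I\otimes{\cal O}_S(R))=1$.
Q.E.D.\vspace{0.3cm}

{\bf 2.3. Sections through a tangent line.} Let $L\subset\PP^4$ be the
line through $o$ tangent to the $t$-axis $\{y=x=0\}$. In this
subsection $S$ is the section of $V$ by a general hyperplane
containing $L$, and $\beta\geqslant2$.

The hyperplanes containing $L$ form a two-dimensional system, while
those tangent to $V$ at a point of $L\cap V$ form a set of dimension
at most one. So $S$ is smooth. The linear part of its local equation
at $o$ is a general combination of $y$ and $x$. Hence $(t,x)$ are
local coordinates on $S$, and $y|_S$ lies in the ideal $(x,t^2)$. In
particular,
\begin{equation}\label{wty}
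\wt(y|_S)\geqslant2.
\end{equation}

Set $C=D|_S$. Call $D$ {\it horizontal} if the projection from $L$
maps it dominantly to $\PP^2$, and {\it vertical} otherwise. When
$L\subset V$, we have $H^2=4$, $(H\cdot L)=1$ and $L^2=-2$ on $S$, and
$|H-L|$ is a free pencil of plane cubics.

{\bf Lemma 2.2.} {\it Let $D$ be horizontal. Then $C=\mu L+R$, where
$R\neq L$ is irreducible and reduced, and $\mu=0$ if $L\not\subset V$.
The integer $k=e-\mu$ is positive, and
$$
p_a(R)=k(3e-k)+1.
$$
If $L\subset V$, then $(R\cdot L)=3e-2k$.}

{\bf Proof.} The first claim is Bertini's theorem for the dominant
morphism $D\setminus L\to\PP^2$. If $L\subset V$, then $R$ does not
lie in a member of $|H-L|$, so $3k=(R\cdot(H-L))>0$. The formulas
follow from $R\sim eH-\mu L$ and $p_a(R)=\frac12R^2+1$. Q.E.D.

{\bf Lemma 2.3.} {\it Let $D$ be vertical. Then
$\wt C\leqslant e(\beta+2)$. If moreover $e=2$, and either
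$L\subset V$ or $(L\cdot V)_o\geqslant3$, then $\wt C\leqslant2\beta$.}

{\bf Proof.} The image of $D$ in $\PP^2$ is a curve. It is not the
line corresponding to $T$, because $D\neq T$. The general line
corresponding to $S$ therefore meets it away from that line. So the
support of $C$ lies in finitely many planes $\Pi_i\supset L$, none of
which is contained in the tangent hyperplane at $o$. Each plane curve
$V\cap\Pi_i$ is smooth at $o$, with tangent line $L$. By Bertini's
theorem $C$ is reduced outside $L$.

Suppose that $L\subset V$. Then $C=\mu L$ near $o$, where $\mu$ is the
coefficient of $L$ in $C$. Since
$$
3(e-\mu)=((C-\mu L)\cdot(H-L))\geqslant0,
$$
we get $\wt C\leqslant\mu\beta\leqslant e\beta$. This gives both
claims.

Suppose that $L\not\subset V$. The components $C_1,\dots,C_r$ of $C$
through $o$ lie in distinct planes $\Pi_i$ and are smooth at $o$.
Moreover,
$$
\deg C_i\geqslant(L\cdot V)_o\geqslant2.
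$$
Near $o$ write $C_i=\{x=\varphi_i(t)\}$, so that
$\wt C_i=\min\{\beta,\ord\varphi_i\}$. Let $C_1$ have the largest
weight. For $i\geqslant2$, the hyperplane section $S\cap\Pi_1$ of $S$
contains $C_1$ but not $C_i$. Hence
$$
\wt C_i\leqslant\ord(\varphi_1-\varphi_i)=(C_1\cdot C_i)_o
\leqslant\deg C_i.
$$
Since $\deg C=4e$ and $(e-1)(\beta-2)\geqslant0$, it follows that
$$
\wt C\leqslant\beta+4e-2\leqslant e(\beta+2).
$$
If $e=2$ and $(L\cdot V)_o\geqslant3$, then $3r\leqslant8$. So
$r\leqslant2$ and $\wt C\leqslant2\beta$. Q.E.D.


\section{Counting lattice points}

This section shows that (\ref{monomials}) contradicts Lemma 2.1. We
treat the case $a\geqslant2$ first, and then the case
$a=1$.\vspace{0.3cm}

{\bf 3.1. The case $a\geqslant2$.} Take $L$, $S$ and $C$ as in
Subsection 2.3, and set $\beta=2b/a\geqslant2$. For a monomial
$t^iy^jx^l$ of $\psi$, the inequality (\ref{monomials}) gives
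$$
i+2j+\beta l\geqslant\frac2a(i+aj+bl)>e(\beta+2).
$$
In view of (\ref{wty}), this means that
$$
\wt C>e(\beta+2).
$$
By Lemma 2.3 the divisor $D$ is horizontal. Write $C=\mu L+R$ and
$k=e-\mu$ as in Lemma 2.2, and put $w=\wt R$.

If $L\subset V$, then near $o$ it is given on $S$ by $x=\varphi(t)$
with $\ord\varphi\geqslant2$. Its weight is
$$
\sigma=\min\{\beta,\ord\varphi\}.
$$
If $L\not\subset V$, then $\mu=0$ and we set $\sigma=\beta$. In both
cases $2\leqslant\sigma\leqslant\beta$ and
\begin{equation}\label{w}
w>k\beta+2e+\mu(\beta-\sigma).
\end{equation}

{\bf Lemma 3.1.} {\it We have $k=1$.}

{\bf Proof.} By (\ref{w}), the term with $j=k$ in (\ref{genus}) is at
least $2e$. For $1\leqslant i\leqslant k-1$, the two numbers
$w-(k\pm i)\beta$ have sum greater than $4e$, so the terms with
$j=k\pm i$ add up to at least $4e-1$. Lemmas 2.1 and 2.2 now give
$$
2e+(k-1)(4e-1)\leqslant k(3e-k)+1.
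$$
This is equivalent to $e(k-2)+k(k-1)\leqslant0$, which is false for
$k\geqslant2$. Q.E.D.\vspace{0.3cm}

{\bf 3.2. A line of multiplicity $e-1$.} We continue with the case
$a\geqslant2$. By Lemma 3.1, $\mu=e-1\geqslant1$. So $L\subset V$, and
$$
p_a(R)=3e,\qquad (R\cdot L)=3e-2.
$$
Set $\varepsilon=\beta-\sigma\geqslant0$. The inequality (\ref{w})
becomes
\begin{equation}\label{w1}
w>\beta+2e+(e-1)\varepsilon.
\end{equation}

{\bf Lemma 3.2.} {\it We have $\sigma\leqslant e-1$.}

{\bf Proof.} Substitute $x=\varphi(t)$ into the equation of $R$. A
monomial $t^ix^j$ acquires order at least
$i+\sigma j\geqslant\frac\sigma\beta(i+\beta j)$. Hence
$$
3e-2\geqslant(R\cdot L)_o\geqslant\frac\sigma\beta\,w.
$$
Inserting (\ref{w1}) and $\beta=\sigma+\varepsilon$, we obtain
$$
(e-2)\sigma>\sigma^2+\varepsilon(e\sigma-3e+2).
$$
If $\varepsilon=0$ or $\sigma\geqslant3$, the last summand is
non-negative, and so $\sigma<e-2$. Otherwise $\sigma=\ord\varphi$ is
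an integer, and so $\sigma=2$. The inequality then reads
$(e-2)(2+\varepsilon)>4$, which forces $e\geqslant3$. Q.E.D.

By (\ref{w1}) and Lemma 3.2,
$$
w-\beta>2e,\qquad
w-2\beta>2e-\sigma+(e-2)\varepsilon\geqslant e+1.
$$
The first two terms of (\ref{genus}) thus add up to at least $3e+1$,
which exceeds $p_a(R)$. This excludes the case
$a\geqslant2$.\vspace{0.3cm}

{\bf 3.3. The case $a=1$.} Now let $S$ be a general hyperplane section
through $o$, and set $\beta=b$. The surface $S$ is smooth, with local
coordinates $(t,x)$ at $o$. The divisor $D$ is not a cone with vertex
$o$, because all lines on $V$ through $o$ lie in $T$. By Bertini's
theorem, $C=D|_S$ is irreducible and reduced. Its arithmetic genus is
$2e^2+1$.

By (\ref{monomials}), $\wt C\geqslant e(b+1)+1$. Splitting the sum in
(\ref{genus}) at $j=e$, we see that it is at least
$$
e(e+1)+b\,\frac{e(e-1)}2+\sum_{i\geqslant1}\max\{0,e+1-bi\}.
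$$
This number is

\noindent --- equal to $2e^2+e$ for $b=1$,

\noindent --- at least $2e^2+e-1$ for $b=2$,

\noindent --- at least $2e^2+\frac12(b-2)e(e-1)$ for $b\geqslant3$.

It exceeds $2e^2+1$ unless $e=2$ and $b\in\{2,3\}$. So only these two
cases remain.\vspace{0.3cm}

{\bf 3.4. End of the proof of Theorem 0.3.} Let $a=1$, $e=2$ and
$\beta=b\in\{2,3\}$. The local equation of $T$ at $o$ has no linear
part, and its quadratic part is the second fundamental form of $V$.
This form vanishes on some direction in the plane $\{dx=0\}$. Since
$t$ and $y$ both have weight 1, a linear change of these two
coordinates preserves (\ref{monomials}). We may therefore assume that
the $t$-axis has this direction, so that the equation of $T$ does not
contain $t^2$.

Take $L$, $S$ and $C$ as in Subsection 2.3. Either $L\subset V$ or
$(L\cdot V)_o\geqslant3$. By (\ref{monomials}) and (\ref{wty}),
$$
\wt C\geqslant2b+3,\qquad \wt(T|_S)\geqslant3.
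$$
By the second claim of Lemma 2.3, $D$ is horizontal. So $C=\mu L+R$ as
in Lemma 2.2, with $\mu\in\{0,1\}$.

Suppose that $\mu=1$. Then $(R\cdot L)=4$, and $\sigma=\wt L$ is an
integer with $2\leqslant\sigma\leqslant b$. As in the proof of
Lemma 3.2,
$$
4\geqslant\frac\sigma b\,\wt R\geqslant\frac\sigma b(2b+3-\sigma).
$$
For $(b,\sigma)=(2,2)$, $(3,2)$, $(3,3)$ the right hand side equals
$5$, $\frac{14}3$, $6$ respectively, a contradiction.

Suppose that $\mu=0$. Then $C=R$ is irreducible and $p_a(C)=9$. For
$w=2b+3$ the sum in (\ref{genus}) is $5+3+1$ if $b=2$, and $6+3$ if
$b=3$. A larger integer $w$ would give a sum greater than 9. Hence
$\wt C=2b+3$, and (\ref{genus}) is an equality. By Lemma 2.1, $C$ is
the only member of $|2H|$ on $S$ of weight greater than $b+2$. But the
non-reduced curve $2T|_S$ belongs to this system and has weight at
least $6>b+2$.

This last contradiction proves Theorem 0.3, and with it Theorems 0.1
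and 0.2.

\begin{thebibliography}{99}\small

\bibitem{ACS} Ahmadinezhad H., Cheltsov I. and Schicho J., On a
conjecture of Tian. Math. Z. {\bf 288} (2018), 217--241.

\bibitem{AM} Artin M. and Mumford D., Some elementary examples of
unirational varieties which are not rational. Proc. London Math. Soc.
{\bf 25} (1972), 75--95.

\bibitem{CP} Cheltsov I. and Park J., Birationally rigid Fano
threefold hypersurfaces. Mem. Amer. Math. Soc. {\bf 246} (2017),
no.~1167.

\bibitem{CPW} Cheltsov I., Park J. and Won J., Log canonical
thresholds of certain Fano hypersurfaces. Math. Z. {\bf 276} (2014),
51--79.

\bibitem{CG} Clemens C.~H. and Griffiths P.~A., The intermediate
Jacobian of the cubic threefold. Ann. of Math. {\bf 95} (1972),
281--356.

\bibitem{Co95} Corti A., Factoring birational maps of threefolds after
Sarkisov. J. Algebraic Geom. {\bf 4} (1995), 223--254.

\bibitem{dFEM} de Fernex T., Ein L. and Musta\c{t}\u{a} M., Bounds for
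log canonical thresholds with applications to birational rigidity.
Math. Res. Lett. {\bf 10} (2003), 219--236.

\bibitem{GM} Goresky M. and MacPherson R., Stratified Morse theory.
Springer, 1988.

\bibitem{IM} Iskovskikh V.~A. and Manin Yu.~I., Three-dimensional
quartics and counterexamples to the L\"uroth problem. Mat. Sb.
{\bf 86} (1971), 140--166.

\bibitem{Kaw} Kawakita M., Divisorial contractions in dimension three
which contract divisors to smooth points. Invent. Math. {\bf 145}
(2001), 105--119.

\bibitem{KM} Koll\'ar J. and Mori S., Birational geometry of algebraic
varieties. Cambridge University Press, 1998.

\bibitem{Laz} Lazarsfeld R., Positivity in algebraic geometry II.
Springer, 2004.

\bibitem{Mas} Massarenti A., Unirational Fano threefolds.
arXiv:2608.22333.

\bibitem{Pukh05} Pukhlikov A.~V., Birational geometry of Fano direct
products. Izv. Math. {\bf 69} (2005), 1225--1255.

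\bibitem{Pukh13} Pukhlikov A.~V., Birationally rigid varieties.
Mathematical Surveys and Monographs {\bf 190}, AMS, 2013.

\bibitem{Pukh20} Pukhlikov A.~V., Rationally connected rational double
covers of primitive Fano varieties. \'Epijournal G\'eom. Alg\'ebrique
{\bf 4} (2020).

\bibitem{Pukh24} Pukhlikov A.~V., Birational rigidity of quartic
three-folds with a double point of rank 3. arXiv preprint, October
2024.

\bibitem{Segre} Segre B., Variazione continua ed omotopia in geometria
algebrica. Ann. Mat. Pura Appl. {\bf 50} (1960), 1--186.

\end{thebibliography}

\end{document}
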